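\documentclass[11pt,a4paper]{article}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,enumitem}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ret}{Ret}

\title{Finite horospherical measures and quarter pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the finite measures invariant under the horospherical foliation of a complete manifold with strictly $1/4$-pinched negative curvature. The dimension and the fundamental group are arbitrary. An ergodic measure is either the volume of a closed horosphere or the Burger-Roblin measure. This extends the horospherical case of Ratner's theorem to variable curvature. The constant $1/4$ is optimal: for every smaller pinching constant, we construct a surface without cusps whose horocyclic flow has uncountably many ergodic probability measures.
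\end{abstract}

\section{Introduction}

The horocyclic flow of a compact negatively curved surface has a single invariant probability measure \cite{Furstenberg,Marcus}, and the same holds for horospherical foliations in higher dimension \cite{BowenMarcus}. On noncompact hyperbolic surfaces, Dani treated the case of finite area \cite{Dani}, and the work of Ratner removed every assumption on the surface.

\begin{theorem*}\cite{Ratner}
Let $M$ be a complete orientable hyperbolic surface. An ergodic probability measure of the horocyclic flow is either carried by a periodic orbit or equal to the normalized Liouville measure.
\end{theorem*}

In variable curvature, the known classifications concern the horospheres that come back to a compact set under the backward geodesic flow. When the Bowen-Margulis measure is finite and the length spectrum is non-arithmetic, Roblin proved that these horospheres carry a unique invariant Radon measure, and he deduced a classification for geometrically finite manifolds \cite[Chapter 6]{Roblin}, extending \cite{Burger}. In nonpositive curvature, Burniol Clotet proved unique ergodicity on the set $\Sigma$ of horocycles that contain a recurrent rank $1$ vector, for surfaces with the duality condition and finite Bowen-Margulis measure \cite{BC}. He ends by asking what happens outside $\Sigma$. For geometrically infinite manifolds, this question is already present in negative curvature. There may be uncountably many ideal points whose rays leave every compact set, and the mixing of the geodesic flow gives no control on the corresponding horospheres.

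In this article we study all horospheres at once. Let $M=\tM/\Gamma$ be a complete connected manifold with pinched negative curvature. A Radon measure on $T^1M$ is \emph{invariant} if it is locally the product of the Riemannian volume of the unstable horospheres by a holonomy invariant transverse measure. On an orientable surface, this means invariance under the horocyclic flow $h_s$ parametrized by arc length. If $\Gamma$ is non-elementary and of divergence type, its Patterson-Sullivan density defines an invariant measure, the \emph{Burger-Roblin measure}, which may be finite or infinite.

\begin{theoremalpha}\label{thmA}
Let $M$ be a complete connected Riemannian manifold of dimension $n\ge2$ with sectional curvature in $[-\kappa^2,-1]$, where $\kappa<2$. Let $m$ be a finite ergodic invariant measure on $T^1M$. Then, up to a constant factor, one of the following holds:
\begin{enumerate}[label={(\roman*)}]
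\item $m$ is the volume of a closed horosphere;
\item $\Gamma$ is non-elementary and of divergence type, and $m$ is the Burger-Roblin measure.
\end{enumerate}
The conclusion holds for any $\kappa\ge1$ if there is a constant $h>(n-1)\kappa/2$ such that $\Delta b\ge h$ for all Busemann functions $b$ of $\tM$.
\end{theoremalpha}

Nothing is assumed about the topology, the injectivity radius, the length spectrum, the Bowen-Margulis measure or the derivatives of the curvature. Since $\Delta b\ge n-1$ always holds, the last assertion contains the first. It also covers all negatively curved locally symmetric spaces. On a strictly $1/4$-pinched surface without cusps, the horocyclic flow therefore has at most one invariant probability measure on the whole of $T^1M$.

One could expect the pinching to be a defect of the method. It is not.

\begin{theoremalpha}\label{thmB}
For every $\kappa>2$, there is a complete connected orientable surface without cusps, with curvature in $[-\kappa^2,-1]$, whose horocyclic flow has uncountably many ergodic invariant probability measures.
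\end{theoremalpha}

Ratner's argument for surfaces compares two nearby horocycles while they drift apart. In variable curvature this comparison is not available, because the arc on which the drift takes place may have negligible length. We replace it by an upper bound on the number of returns of a horosphere to a compact set (Theorem \ref{thm_returns}), valid for ergodic Radon measures that come neither from a conformal density nor from a single horosphere. The bound is the square root of the largest volume growth allowed by the curvature, and this explains the constant $1/4$. Its proof combines a version of Mather's graph argument \cite{Mather} with a scale by scale count, in the spirit of the local entropy averages of Hochman and Shmerkin \cite{HS}.

In constant curvature, Sarig \cite{Sarig10} and Landesberg and Lindenstrauss \cite{LL} obtained quasi-invariance of Radon measures under the geodesic flow from assumptions on the geometry along rays. Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} constructed hyperbolic surfaces where it fails for an infinite measure. In the proof of Theorem \ref{thmB} we borrow their idea of prescribing a family of almost minimizing rays. The new point is to make the measure finite.

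\section{Measures on the space of horospheres}

\subsection{Notation}

Until Section \ref{sec_example}, the curvature lies in $[-\kappa^2,-1]$ for some $\kappa\ge1$. Fix $x_0\in\tM$. Let $\HH$ be the set of \emph{horofunctions}
\[
b(x)=s+\lim_{z\to\xi}\big(d(x,z)-d(x_0,z)\big),\qquad \xi\in\partial\tM,\ s\in\RR .
\]
The point $\xi=\xi(b)$ is the \emph{center} of $b$, and $b\mapsto(\xi(b),b(x_0))$ identifies $\HH$ with $\partial\tM\times\RR$. Horofunctions are $C^2$, and their level sets have principal curvatures in $[1,\kappa]$ \cite{HI}. The unstable horosphere associated to $b$ is $\{\nabla b(x)\,|\,b(x)=0\}$. The group $\Gamma$ acts by $\gamma b=b\circ\gamma^{-1}$.

Invariant measures $m$ on $T^1M$ correspond to $\Gamma$-invariant Radon measures $\nu$ on $\HH$, and $m$ is ergodic when $\nu$ is. If $\mathcal{D}$ is a Borel fundamental domain in $\tM$, then
\begin{equation}\label{mass}
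m(T^1M)=\int_\HH \vol(\{b=0\}\cap\mathcal{D})\,\dd\nu(b).
\end{equation}
An invariant conformal density of dimension $\alpha\in\RR$ is a family of finite measures $\mu_x$ on $\partial\tM$ with $\gamma_*\mu_x=\mu_{\gamma x}$ and $\frac{\dd\mu_y}{\dd\mu_x}(\xi(b))=e^{-\alpha(b(y)-b(x))}$. We say that $\nu$ is \emph{conformal} if $\dd\nu=e^{\alpha s}\,\dd s\,\dd\mu_{x_0}(\xi)$ for such a density. The coarea formula then gives $m(T^1M)=\int_M\|\mu_x\|\,\dd x$.

The Gromov product $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ extends to $y,z\in\tM\cup\partial\tM$. If $\xi,\xi'$ are the centers of $b,b'$, then
\begin{equation}\label{gromov}
\begin{split}
2(\xi|y)_x&=d(x,y)+b(x)-b(y),\\
2(\xi|\xi')_y&=2(\xi|\xi')_x+b(y)-b(x)+b'(y)-b'(x).
\end{split}
\end{equation}
In a CAT$(-1)$ space, the function $(y,z)\mapsto e^{-(y|z)_x}$ satisfies the triangle inequality \cite{NS}. Letting $x$ tend to $\xi(b)$, we see that so does
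\[
D_b(y,z)=\exp\tfrac12\big(d(y,z)-b(y)-b(z)\big),\qquad y,z\in\tM .
\]

Let $\varepsilon_0>0$ be smaller than the Margulis constant. A point $x$ is \emph{thick} if $d(x,\gamma x)\ge\varepsilon_0$ for all $\gamma\ne1$.

\begin{lemma}\label{thick}
If no nontrivial element of $\Gamma$ fixes $\xi$, then every ray to $\xi$ passes through thick points at arbitrarily large times.
\end{lemma}

\begin{proof}
Otherwise, each point $\sigma(t)$ of a subray is moved by less than $\varepsilon_0$ by some $\gamma_t\ne1$. By the Margulis lemma and connectedness, the $\gamma_t$ lie in one elementary subgroup \cite[Section 3.5]{Bowditch}. As $\Gamma$ has no torsion, they fix a common ideal point $p$, and $p\ne\xi$. The displacement of $\gamma_t$ does not increase along the ray from $\sigma(t)$ to $p$, and these rays all meet a fixed compact set. So the $\gamma_t$ take finitely many values. One of them occurs for arbitrarily large $t$ and fixes $\xi$.
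\end{proof}

\subsection{Three types of ergodic measures}

The next lemma is a form of Sarig's cocycle reduction \cite{Sarig04}.

\begin{lemma}\label{types}
Let $\nu$ be an ergodic $\Gamma$-invariant Radon measure on $\HH$ that is not carried by a single orbit. Then each fiber $\{b\,|\,\xi(b)=\xi\}$ is negligible. Moreover, either $\nu$ is conformal, or there are a discrete subgroup $\Lambda\subset\RR$ and a Borel function $u$ on $\partial\tM$ such that
\begin{equation}\label{graph}
b(x_0)\in u(\xi(b))+\Lambda\quad\text{for $\nu$-almost every }b.
\end{equation}
\end{lemma}

\begin{proof}
The stabilizer of an ideal point either preserves its horofunctions or is generated by a hyperbolic isometry. In both cases it acts on the fiber by a discrete group of translations. An ergodic measure that charges a fiber is therefore carried by one orbit.

Disintegrate $\nu$ into Radon measures $\nu_\xi$ on the fibers, defined up to scalars. The pullback of $\nu_{\xi(b)}$ by $t\mapsto b+t$ is a Radon measure on $\RR$, whose proportionality class is a $\Gamma$-invariant function of $b$. By ergodicity, it is almost everywhere the class of a fixed measure $\lambda$. Thus $\lambda$ is carried by the closed subgroup $\Lambda$ of translations that preserve $\lambda$ up to a scalar. If $\Lambda$ is discrete, we get \eqref{graph}. If $\Lambda=\RR$, then $\lambda$ is proportional to $e^{\alpha t}\dd t$, and the invariance of $\nu$ says that it is conformal.
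\end{proof}

There are only countably many fixed points of nontrivial elements. So, in the situation of Lemma \ref{types}, we may discard their fibers. Then $\Gamma$ acts freely, and Lemma \ref{thick} applies to every center.

\subsection{Nearby horospheres and returns}

Fix such a measure $\nu$ and a number $R\ge1$, and put
\[
K=\{b\,|\,|b(x_0)|\le R\},\qquad K^+=\{b\,|\,|b(x_0)|\le 4R\},\qquad A=e^{3R}.
\]
We take $R$ large enough that $\nu(K)>0$. On $\HH$ we use the pseudo-distance $\rho(b,b')=e^{-(\xi(b)|\xi(b'))_{x_0}}$. Its closed balls in $K$ and in $K^+$ are denoted by $U(b,r)$ and $U^+(b,r)$.

The set of \emph{returns} of $b\in K$ is $\Ret(b)=\{\gamma\in\Gamma\,|\,\gamma^{-1}b\in K\}$. It carries the distance given by $d_b(\gamma,\gamma')=D_b(\gamma x_0,\gamma'x_0)$ for $\gamma\neq\gamma'$. Let $V(b,r)$ be the closed ball of radius $r$ about $1$, and set
\[
F(b,r)=\nu(U(b,r)),\qquad N(b,r)=\#V(b,r).
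\]
The ball of radius $r$ about a return $\gamma$ is $\gamma V(\gamma^{-1}b,r)$. For almost every $b\in K$, we have $F(b,r)>0$ for all $r>0$. The invariance of $\nu$ gives the \emph{mass transport formula}: for measurable $f\ge0$,
\begin{equation}\label{mtp}
\int_K\sum_{\gamma\in\Ret(b)}f(b,\gamma)\,\dd\nu(b)=\int_K\sum_{\gamma\in\Ret(b)}f(\gamma^{-1}b,\gamma^{-1})\,\dd\nu(b).
\end{equation}

\begin{lemma}\label{exchange}
Let $0<\omega\le1$, $b,b'\in K$ and $\gamma\in\Ret(b)$. If $d_b(1,\gamma)\rho(b,b')\le\omega e^{-R}/4$, then
\[
|b'(\gamma x_0)-b(\gamma x_0)-b'(x_0)+b(x_0)|\le\omega
\quad\text{and}\quad \gamma^{-1}b'\in U^+(\gamma^{-1}b,A\rho(b,b')).
\]
\end{lemma}

\begin{proof}
Assume $\gamma\ne1$. Let $y=\gamma x_0$ and let $\xi,\xi'$ be the centers. We have $e^{(\xi|y)_{x_0}}\le e^Rd_b(1,\gamma)$, so the triangle inequality gives $|e^{(\xi|y)_{x_0}-(\xi'|y)_{x_0}}-1|\le\omega/4$. The two products thus differ by at most $\omega/2$, which is the first claim by \eqref{gromov}. It follows that $|b'(y)|\le3R+1$ and, again by \eqref{gromov}, that $(\xi|\xi')_y\ge(\xi|\xi')_{x_0}-3R$.
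\end{proof}

Both distances can be read from a point on the ray to the center. The terms $O(1)$ below depend only on $R$.

\begin{lemma}\label{scale}
Let $b\in K$, $t\ge0$, and let $x$ be the point at distance $t$ from $x_0$ on the ray to $\xi(b)$. For $b',b''\in U(b,7e^{-t})$ and $\gamma,\gamma'\in V(b,7e^t)$, we have $b'(x)=-t+O(1)$ and $d(x,\gamma x_0)=t+O(1)$, and
\begin{align*}
(\xi(b')|\xi(b''))_x&=-t-\log\rho(b',b'')+O(1),\\
(\gamma x_0|\gamma'x_0)_x&=t-\log d_b(\gamma,\gamma')+O(1)\qquad(\gamma\ne\gamma').
\end{align*}
\end{lemma}

\begin{proof}
The triangle inequality gives $e^{-t}\le e^{-(\xi(b')|x)_{x_0}}\le8e^{-t}$, hence the estimate of $b'(x)$. Since $D_b(x,x_0)\le e^{t+R}$, it also gives $D_b(x,\gamma x_0)\le(7+e^R)e^t$, so $d(x,\gamma x_0)\le t+O(1)$. The opposite bound holds because $b$ is $1$-Lipschitz. The last two formulas follow from \eqref{gromov} and the definitions.
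\end{proof}

\section{Growth of the number of returns}

In this section we prove the following result, in which $\kappa$ is arbitrary and $m$ may be infinite.

\begin{theorem}\label{thm_returns}
Let $\nu$ be an ergodic $\Gamma$-invariant Radon measure on $\HH$ that is neither conformal nor carried by a single orbit. Then, for almost every $b\in K$,
\[
\liminf_{t\to+\infty}\frac1t\log N(b,e^t)\le\frac{(n-1)\kappa}{2}.
\]
\end{theorem}

Think of $N(b,e^t)$ as the number of rays that have merged with the ray of $b$ by time $t$, and of $1/F(b,e^{-t})$ as the amount of branching up to that time. We show that the product of the two grows at rate at most $(n-1)\kappa$, and then that merging cannot exceed branching.

\subsection{A bound at one scale}

Rays from $q$ points to $p$ ideal points form $pq$ geodesics. If all the cross ratios almost vanish, these geodesics cannot come close to each other without being almost parallel. This limits the product $pq$, and not just each factor.

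\begin{lemma}\label{mather}
For every $B\ge1$ there is $C>0$, and for every $L\ge1$ there are $\varepsilon,T>0$, with the following property. Let $a_1,\dots,a_p$ be horofunctions with centers $\xi_k$, let $x,y_1,\dots,y_q\in\tM$, and let $s_1,\dots,s_q\in\RR$. Assume that, for all $i,k$ and all $i'\ne i$, $k'\ne k$,
\begin{gather*}
d(x,y_i)\ge T,\qquad(\xi_k|y_i)_x\le B,\qquad |a_k(y_i)-s_i|\le\varepsilon,\\
(\xi_k|\xi_{k'})_x\le L+B,\qquad(y_i|y_{i'})_x\le L+B .
\end{gather*}
Then $pq\le Ce^{(n-1)\kappa L}$.
\end{lemma}

\begin{proof}
The ray from $y_i$ to $\xi_k$ contains a unit segment $I_{ik}$ in the ball $B(x,B')$, where $B'$ depends only on $B$. Put
\[
r=L+B+B'+1,\qquad \zeta=e^{-\kappa r}/8,\qquad \varepsilon=\zeta^2,\qquad T=r+B'+2 .
\]
Let $c_i=d(y_i,\cdot)$ and $f_{ik}=c_i+a_k-a_k(y_i)$. The function $f_{ik}$ is nonnegative, vanishes on $I_{ik}$, and has Hessian at most $4\kappa$ on $B(x,B'+1)$.

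Suppose that a point $z\in I_{ik}$ is within distance $\zeta$ of $I_{i'k'}$. Then $f_{ik}(z)=0$ and $f_{i'k'}(z)\le2\kappa\zeta^2$. The function $f_{ik'}+f_{i'k}-f_{ik}-f_{i'k'}$ is a constant of absolute value at most $4\varepsilon$. Hence $f_{ik'}(z)$ and $f_{i'k}(z)$ are at most $6\kappa\zeta^2$. Let $f$ be either of these two functions. Moving a distance $\zeta$ against its gradient, we get
\[
0\le6\kappa\zeta^2-\zeta|\nabla f(z)|+2\kappa\zeta^2,
\]
so $|\nabla f(z)|\le8\kappa\zeta$. Since $\nabla c_i=-\nabla a_k$ at $z$, this reads
\[
|\nabla a_{k'}-\nabla a_k|\le8\kappa\zeta,\qquad|\nabla c_{i'}-\nabla c_i|\le8\kappa\zeta\qquad\text{at }z.
\]
By Rauch's comparison theorem, the geodesics from $z$ to $\xi_k$ and to $\xi_{k'}$ are within distance $1$ at time $r$. So are those to $y_i$ and to $y_{i'}$. Both $(\xi_k|\xi_{k'})_x$ and $(y_i|y_{i'})_x$ are then at least $r-\frac12-B'>L+B$, which forces $k=k'$ and $i=i'$.

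The $\zeta/2$-neighborhoods of the $pq$ segments are therefore disjoint. Each has volume at least $c_n\zeta^{n-1}$, and they lie in a ball of bounded volume.
\end{proof}

\subsection{Two covering lemmas}

The first lemma lets us multiply bounds obtained at different scales. A set is \emph{$r$-separated} if its mutual distances are larger than $r$.

Let $Z$ be a pseudo-metric space with a Borel measure $\lambda$ that is finite on balls. Let $r_i=r_0e^{-iL}$, with $e^L\ge7$, and let $0<\eta<1$. Assume that, for $0\le i<J$, a $3r_{i+1}$-separated subset of a ball of radius $6r_i$ has at most $P$ points. We say that $i$ is \emph{regular} for $z$ if
\[
\lambda(B(z,r_{i+1}))\ge\eta\,\lambda(B(z,r_{i-1})).
\]
In this case, let $n_i(z)$ be the largest cardinality of a $3r_{i+1}$-separated set of points $z'\in B(z,6r_i)$ with $\lambda(B(z',r_{i+1}))\ge\eta\,\lambda(B(z,r_i))$. Otherwise, let $n_i(z)=P$. In both cases $1\le n_i(z)\le P$.

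\begin{lemma}\label{coding}
If $Y\subset Z$ is a Borel set of diameter at most $6r_0$, then, as an upper integral,
\[
\int_Y\frac{\dd\lambda(z)}{\lambda(B(z,6r_J))\prod_{i=0}^{J-1}2n_i(z)}\le1 .
\]
\end{lemma}

\begin{proof}
We construct nested finite partitions of $Y$ into weighted cells, of diameter at most $6r_i$ at stage $i$. We start from $Y$ with weight $1$. Split a cell of stage $i$ into two parts, according to whether $i$ is regular, and give each part half of the weight. Using a maximal $3r_{i+1}$-separated subset of each part, cut it into at most as many cells of diameter at most $6r_{i+1}$, and share the weight equally.

If $z,z'$ belong to the regular part, then $B(z,r_i)\subset B(z',r_{i-1})$, so $\lambda(B(z',r_{i+1}))\ge\eta\lambda(B(z,r_i))$. Thus, in all cases, the part containing $z$ is cut into at most $n_i(z)$ cells. The cell $C$ of stage $J$ that contains $z$ has weight at least $\prod(2n_i(z))^{-1}$ and lies in $B(z,6r_J)$. So the integral over $C$ is at most the weight of $C$, and the weights add up to at most $1$.
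\end{proof}

The second lemma consists of two maximal inequalities. Let $\mathcal{R}$ be a countable set of positive radii.

\begin{lemma}\label{maximal}
Let $\tau>0$ and let $E\subset K^+$ be a Borel set. Each of the following sets has measure at most $\nu(E)/\tau$:
\begin{enumerate}[label={(\roman*)}]
\item the set of $b\in K$ such that $\nu(E\cap U^+(b,r))>\tau F(b,5r)$ for some $r\in\mathcal{R}$;
\item the set of $b\in K$ such that $\#\{\gamma\in V(b,r)\,|\,\gamma^{-1}b\in E\}>\tau N(b,2r)$ for some $r\in\mathcal{R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mathcal{R}$ is finite. Then (i) follows from the $5r$-covering lemma. Let $S$ be the set in (ii) and, for $b\in S$, let $r(b)$ be the largest radius that works. Since the action is free, we can color $K$ measurably by positive integers so that $b$ and $\gamma^{-1}b$ have different colors whenever $0<d_b(1,\gamma)\le2\max\mathcal{R}$.

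In each $\Ret(b)$, consider the balls of center $\gamma$ and radius $r(\gamma^{-1}b)$, where $\gamma^{-1}b\in S$. Go through them by decreasing radius, and by increasing color for a given radius. Keep a ball if it meets none of those already kept. The kept balls are disjoint and their doubles contain all the centers. The rule is equivariant, so $\gamma$ is kept exactly when $\gamma^{-1}b$ belongs to a certain Borel set $S'\subset S$. Two applications of \eqref{mtp} give
\[
\nu(S)\le\int_{S'}N(b,2r(b))\,\dd\nu\le\frac1\tau\int_{S'}\#\{\gamma\in V(b,r(b))\,|\,\gamma^{-1}b\in E\}\,\dd\nu\le\frac{\nu(E)}\tau. \qedhere
\]
\end{proof}

\subsection{Proof of the bound on returns}

Let $\nu$ be as in Theorem \ref{thm_returns}, so that \eqref{graph} holds. Fix $\omega\in(0,1]$ such that $\Lambda$ is $5\omega$-separated, and put $\theta=\omega e^{-4R}/1000$. For $L$ with $e^L\ge175A^2$, we consider the scales
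\[
u_j=e^{-jL},\qquad v_j=\theta e^{jL}.
\]
By the choice of $\theta$, Lemma \ref{exchange} applies whenever $d_b(1,\gamma)\le7v_j$ and $\rho(b,b')\le35Au_j$.

There is $P=P(L)$ that bounds the cardinality of the $3u_{j+1}$-separated subsets of $U(b,6u_j)$ and of the $3v_{j-1}$-separated subsets of $V(b,6v_j)$, for all $b\in K$ and $j\ge0$. Indeed, by Lemma \ref{scale} with $t=jL$, the corresponding centers, or orbit points, have mutual Gromov products at $x$ bounded by some $L'=L+O(1)$. The geodesics from $x$ to those outside $B(x,L'+1)$ cut its boundary in points at mutual distances at least $2$. The orbit points inside the ball are uniformly separated. In both cases volume comparison bounds their number.

Fix $\eta\in(0,1)$. We use the numbers $n_i$ of Lemma \ref{coding} in two spaces. In $(K,\rho,\nu)$, we write $p_j(b)$ for the number attached to the point $b$ and to the passage from $u_j$ to $u_{j+1}$. In $(\Ret(b),d_b)$ with the counting measure, we write $q_j(b)$ for the number attached to the point $1$ and to the passage from $v_j$ to $v_{j-1}$. We say that $j$ is \emph{good} for $b$ if both passages are regular, that is,
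\begin{equation}\label{good}
F(b,u_{j+1})\ge\eta F(b,u_{j-1}),\qquad N(b,v_{j-1})\ge\eta N(b,v_{j+1}).
\end{equation}

\begin{proposition}\label{onescale}
There is $C$, independent of $L$ and $\eta$, such that $p_j(b)q_j(b)\le Ce^{(n-1)\kappa L}$ for almost every $b\in K$ and all sufficiently large $j$ that are good for $b$.
\end{proposition}

\begin{proof}
Let $\beta>0$. Choose $Q\ge\max(1,\nu(K^+)/\beta)$, and then $\tau>0$ with $\tau QP<\eta^2$. By Lusin's theorem, there is a compact set $G\subset K^+$ with $\nu(K^+\setminus G)\le\beta\tau^2$, on which \eqref{graph} holds and $u\circ\xi$ is continuous. By compactness,
\begin{equation}\label{lusin}
\operatorname{dist}(b'(x_0)-b''(x_0),\Lambda)\to0\quad\text{as }\rho(b',b'')\to0,\quad b',b''\in G .
\end{equation}
Define three subsets of $K$:
\begin{align*}
E_0&=\{b\,|\,\exists j,\ \nu(U^+(b,35A^2u_j))>QF(b,175A^2u_j)\},\\
E_1&=(K\setminus G)\cup\{b\,|\,\exists j,\ \nu(U^+(b,7Au_j)\setminus G)>\tau F(b,35Au_j)\},\\
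E_2&=\{b\,|\,\exists j,\ \#\{\gamma\in V(b,7v_j)\,|\,\gamma^{-1}b\in E_1\}>\tau N(b,14v_j)\}.
\end{align*}
Lemma \ref{maximal} gives $\nu(E_0)\le\beta$, $\nu(E_1)\le2\beta\tau$ and $\nu(E_2)\le2\beta$. As $\beta$ is arbitrary, it suffices to treat $b\notin E_0\cup E_2$ with $F(b,\cdot)>0$, with a constant $C$ independent of $\beta$. Let $j$ be good, and write $p=p_j(b)$ and $q=q_j(b)$.

We first choose $q$ returns. By the definition of $q$ and \eqref{good}, there are $q$ balls of radius $v_{j-1}$ in $V(b,7v_j)$, with $3v_{j-1}$-separated centers, each having at least $\eta^2N(b,v_{j+1})>\tau N(b,14v_j)$ elements. Since $b\notin E_2$, each of them contains a return $\gamma_i$ with $\gamma_i^{-1}b\notin E_1$. The $\gamma_i$ are $v_{j-1}$-separated.

Next we choose $p$ horofunctions. For each $i$, we apply Lemma \ref{exchange} to $\gamma_i\in\Ret(b)$ and then to $\gamma_i^{-1}\in\Ret(\gamma_i^{-1}b)$. With the invariance of $\nu$, this gives
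\begin{align*}
\nu\{b'\in U(b,7u_j)\,|\,\gamma_i^{-1}b'\notin G\}&\le\nu(U^+(\gamma_i^{-1}b,7Au_j)\setminus G)\le\tau F(\gamma_i^{-1}b,35Au_j)\\
&\le\tau\,\nu(U^+(b,35A^2u_j))\le\tau QF(b,u_{j-1}).
\end{align*}
The union of these $q\le P$ sets has measure less than $\eta^2F(b,u_{j-1})$. On the other hand, $U(b,7u_j)$ contains $p$ balls of radius $u_{j+1}$, with $3u_{j+1}$-separated centers, each of measure at least $\eta^2F(b,u_{j-1})$. So we find $u_{j+1}$-separated horofunctions $b_1,\dots,b_p\in U(b,7u_j)$ such that $\gamma_i^{-1}b_k\in G$ for all $i$ and $k$.

Put $y_i=\gamma_ix_0$. The elements $\gamma_i^{-1}b_k$ and $\gamma_i^{-1}b$ of $G$ are within distance $7Au_j$. By \eqref{lusin}, the number $b_k(y_i)-b(y_i)$ is within $\varepsilon_j$ of $\Lambda$, where $\varepsilon_j\to0$. By Lemma \ref{exchange}, it varies by at most $2\omega$ with $i$. For large $j$, the nearest element $\ell_k$ of $\Lambda$ is thus independent of $i$, and $a_k=b_k-\ell_k$ satisfies
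\[
|a_k(y_i)-b(y_i)|\le\varepsilon_j\quad\text{for all }i,k .
\]
Let $x$ be the point of Lemma \ref{scale} for $t=jL$. That lemma gives $d(x,y_i)=jL+O(1)$. It shows that the mutual Gromov products at $x$ of the $y_i$, and those of the $\xi(b_k)$, are at most $L+O(1)$. Since $|b_k(y_i)|\le4R$, it also gives $(\xi(b_k)|y_i)_x=O(1)$ by \eqref{gromov}. These constants depend only on $R$ and $\theta$. For large $j$, Lemma \ref{mather} applies with $s_i=b(y_i)$.
\end{proof}

\begin{proposition}\label{allscales}
For almost every $b\in K$,
\[
\limsup_{t\to+\infty}\frac1t\log\frac{N(b,e^t)}{F(b,e^{-t})}\le(n-1)\kappa .
\]
\end{proposition}

\begin{proof}
Let $w_J(b)^{-1}=N(b,6v_0)\prod_{j=1}^J2q_j(b)$. Lemma \ref{coding} in $\Ret(b)$, with $r_i=v_{J-i}$ and $Y=V(b,v_J)$, gives $\sum_{\gamma\in V(b,v_J)}w_J(\gamma^{-1}b)\le1$. By \eqref{mtp},
\[
\int_KN(b,v_J)w_J(b)\,\dd\nu(b)\le\nu(K).
\]
We also apply Lemma \ref{coding} to $Y=K$, with $r_i=u_i$. By the Borel-Cantelli lemma, for almost every $b$ and all large $J$,
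\begin{equation}\label{products}
N(b,v_J)\le J^2N(b,6v_0)\prod_{j=1}^J2q_j(b),\qquad\frac1{F(b,6u_J)}\le J^2\prod_{j=0}^{J-1}2p_j(b).
\end{equation}
Since $p_j,q_j\le P$, the logarithms of the left-hand sides are eventually at most $2J\log(2P)$. Now $N$ and $F$ are monotone in the radius, and each failure of \eqref{good} changes one of them by a factor $1/\eta$ over two steps. So the upper density of the indices that are not good is at most $8\log(2P)/\log(1/\eta)$.

We multiply the two inequalities \eqref{products}, and use Proposition \ref{onescale} at the large good indices and $p_jq_j\le P^2$ at the others. Given $t$, we can choose $J$ with $JL=t+O_L(1)$, $v_J\ge e^t$ and $6u_J\le e^{-t}$. The upper limit in the statement is therefore at most
\[
(n-1)\kappa+\frac{\log(4C)}L+\frac{16\log^2(2P)}{L\log(1/\eta)} .
\]
We let $\eta\to0$ and then $L\to+\infty$, along sequences.
\end{proof}

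\begin{proof}[Proof of Theorem \ref{thm_returns}]
By Lemma \ref{thick}, the point $x$ at time $t$ on the ray from $x_0$ to $\xi(b)$ is thick for arbitrarily large $t$. Fix such a time. For $\gamma\in V(b,\theta e^t)$, the sets $\gamma^{-1}U(b,e^{-t})$ are contained in $K^+$ by Lemma \ref{exchange}. We claim that their overlap is bounded independently of $t$.

Suppose that $b''=\gamma^{-1}b'$ with $b'\in U(b,e^{-t})$. As above, $(\xi(b')|\gamma x_0)_x=O(1)$ and $d(x,\gamma x_0)=t+O(1)$. Hence $\gamma^{-1}x$ is at bounded distance from the point at time $t$ on the ray from $x_0$ to $\xi(b'')$. Since $x$ is thick, only a bounded number of $\gamma$ have this property for a given $b''$. This proves the claim, and so
\[
N(b,\theta e^t)F(b,e^{-t})\le C\nu(K^+).
\]
Multiplying by the estimate of Proposition \ref{allscales}, we obtain $N(b,\theta e^t)^2\le e^{((n-1)\kappa+o(1))t}$ along the thick times.
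\end{proof}

\section{Classification of the finite measures}

\subsection{Finite measures are conformal}

\begin{proposition}\label{conformal}
Assume that $\Delta b\ge h>(n-1)\kappa/2$ for all $b\in\HH$. If $m$ is finite and ergodic, then $\nu$ is conformal or carried by a single orbit.
\end{proposition}

\begin{proof}
Assume that $\nu$ is not carried by a single orbit. For $b\in K$, let $W(b,r)=\{y\,|\,b(y)=0,\ D_b(x_0,y)\le r\}$. Let $t\ge R+1$, and let $x$ be as in Lemma \ref{scale}. By the coarea formula, some level set of $b$ meets $B(x,1)$ in a set of volume at least $c_n>0$. We push this set along $\nabla b$ to the level $0$. Its volume is multiplied by at least $e^{h(t-R-1)}$, and its points end within distance $t+R+2$ of $x$. By the triangle inequality for $D_b$, there are constants $c,C>0$ with
\begin{equation}\label{volume}
\vol(W(b,Ce^t))\ge ce^{ht}.
\end{equation}

Let $f(b,y)=1/N(b,2r)$ if $b\in K$ and $y\in W(b,r)$, and $f(b,y)=0$ otherwise. For given $b$ and $y$, the points $\gamma x_0$ such that $f(\gamma^{-1}b,\gamma^{-1}y)\ne0$ are within $D_b$-distance $2r$ of each other. Hence $\sum_\gamma f(\gamma^{-1}b,\gamma^{-1}y)\le1$. Unfolding \eqref{mass}, we get
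\[
\int_K\frac{\vol(W(b,r))}{N(b,2r)}\,\dd\nu(b)\le m(T^1M)<\infty .
\]
By \eqref{volume} and the Borel-Cantelli lemma, $\liminf\frac1t\log N(b,e^t)\ge h$ almost everywhere on $K$. Theorem \ref{thm_returns} shows that $\nu$ is conformal.
\end{proof}

\subsection{Uniqueness of the conformal measure}

An ideal point is \emph{radial} if the projection to $M$ of a ray to this point returns to some compact set at arbitrarily large times. We use the following part of the Hopf-Tsuji-Sullivan theorem \cite[Th\'eor\`eme 1.7 and Corollaire 1.8]{Roblin}. If $\Gamma$ is non-elementary and an invariant conformal density of dimension $\alpha\ge0$ charges the radial points, then $\alpha$ is the critical exponent, $\Gamma$ is of divergence type, and the invariant density of dimension $\alpha$ is unique up to a scalar. The next result needs no restriction on $\kappa$.

\begin{proposition}\label{radial}
Let $\{\mu_x\}$ be an invariant conformal density of dimension $\alpha$ without atoms. If $\Phi(x)=\|\mu_x\|$ is integrable on $M$, then $\alpha\ge0$ and $\mu_{x_0}$ charges the radial points.
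\end{proposition}

\begin{proof}
Normalize $\Phi(x_0)=1$. Let $O_y(z,D)$ be the set of endpoints of the rays from $y$ that meet $B(z,D)$. Seen from $x_0$, the complement of $O_y(x_0,D)$ has a diameter that tends to $0$ as $D\to\infty$, uniformly in $y$. As there are no atoms, we can fix $D$ so that $\mu_{x_0}(O_y(x_0,D))\ge3/4$ for all $y$. For every set $W$ with $\mu_{x_0}(W)\ge1/2$, it follows that
\begin{equation}\label{shadow}
\mu_y(W\cap O_y(x_0,D))\ge ce^{-\alpha d(y,x_0)}.
\end{equation}
If $\alpha<0$, then $\Phi$ tends to infinity at infinity in $\tM$. This is impossible for an invariant function that is integrable on $M$.

Suppose that the radial points are negligible. Then there are an integer $k$ and a set $W$ with $\mu_{x_0}(W)\ge1/2$ such that each ray from $x_0$ to $W$ meets at most $k$ balls $B(\gamma x_0,2D)$. For fixed $y$, a point $\xi$ lies in at most $k$ of the sets $\gamma W\cap O_y(\gamma x_0,D)$. Indeed, among the corresponding balls $B(\gamma x_0,D)$, let $B(\gamma_1x_0,D)$ be the first one met by the ray from $y$ to $\xi$. Then the ray from $\gamma_1x_0$ to $\xi$ meets all their doubles. Summing \eqref{shadow} over the points $\gamma^{-1}y$, we find
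\[
\sum_\gamma e^{-\alpha d(y,\gamma x_0)}\le C\Phi(y).
\]
By conformality, the rays from $x_0$ that meet $\Gamma B(y,\varepsilon_0)$ therefore have $\mu_{x_0}$-measure at most
\[
C\,\Phi(y)\sum_\gamma e^{-\alpha d(x_0,\gamma y)}\le C'\Phi(y)^2 .
\]

Take a maximal $\varepsilon_0$-separated subset $\{y_i\}$ of the thick part of $M$. The balls of radius $\varepsilon_0/2$ about these points are embedded and disjoint, and $\log\Phi$ is Lipschitz. So $\sum\Phi(y_i)$ converges, and so does $\sum\Phi(y_i)^2$. By the Borel-Cantelli lemma, almost every ray meets only finitely many of the closed balls $B(y_i,\varepsilon_0)$. These balls cover the thick part. By Lemma \ref{thick}, almost every ray returns to one of them at arbitrarily large times, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $\nu$ is carried by one orbit, this orbit is locally finite because $\nu$ is Radon. It defines a closed horosphere in $T^1M$, and we are in case (i). Otherwise $\nu$ is conformal by Proposition \ref{conformal}, and its density has no atoms by Lemma \ref{types}. By Proposition \ref{radial}, it charges the radial points. These are then uncountable, so $\Gamma$ is non-elementary, and the Hopf-Tsuji-Sullivan theorem gives (ii).
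\end{proof}

\begin{corollary}
Let $M$ be a complete connected orientable surface without cusps, with curvature in $[-\kappa^2,-1]$ and $\kappa<2$. Then $h_s$ has at most one invariant probability measure $m$. Let $f$ be a continuous function with compact support, and assume that $\int f\,\dd m=0$ if $m$ exists. Then $\frac1T\int_0^Tf\circ h_s\,\dd s$ tends to $0$ uniformly on $T^1M$ as $T\to+\infty$.
\end{corollary}

\begin{proof}
There are no periodic horocycles, so uniqueness follows from Theorem \ref{thmA} and the ergodic decomposition. Every vague limit of averages along arcs whose lengths tend to infinity is an invariant measure of mass at most $1$. It therefore gives the integral $0$ to $f$.
\end{proof}

\section{Surfaces with many invariant measures}\label{sec_example}

We now prove Theorem \ref{thmB}. We first build a hyperbolic surface on which rays alternately branch and merge. Then we bring the curvature closer to zero outside the convex core, so that horocycles spend little time there.

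Put $a=1/\kappa$ and fix $a<\delta<s_0<1/2$. We will choose a large number $E$, and then a large integer $k_0$. Until the proof of Lemma \ref{decay} is complete, the constants $C$ and $C_1$ do not depend on these two choices.

\subsection{Construction of the surface and of the measure}

For $k>k_0$, set
\[
N_k=\lceil e^{\delta k^2+Ek}\rceil,\qquad V_k=\prod_{k_0<i\le k}N_i,\qquad t_k=\sum_{k_0<i\le k}i^2-\frac{k^2}2 .
\]
In the upper half-plane, let $L_{k,l}$, $1\le l\le N_k$, be the semicircle of center $le^{-k}/N_k$ and radius $e^{-k^2/2}$. We mark its highest point. Since $\delta<1/2$, the radii are much smaller than the spacing when $k_0$ is large. Let $\iota(z)=-1/z$. For $k\ge k_0$, let $P_k$ be the convex region bounded by the geodesics $L_{k,l}$ (absent if $k=k_0$) and $\iota L_{k+1,l}$.

We glue $L_{k,l}\subset P_k$ to $\iota L_{k,l}\subset P_{k-1}$, matching the marked points and respecting the orientations of the pieces. The resulting geodesic is a \emph{door of level $k$}. It is crossed \emph{upwards} when going from $P_{k-1}$ to $P_k$. We have the formulas
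\[
\cosh d(z,\iota z')=1+\frac{|1+zz'|^2}{2\operatorname{Im}z\operatorname{Im}z'},\qquad
\cosh d(z,z')=1+\frac{|z-z'|^2}{2\operatorname{Im}z\operatorname{Im}z'} .
\]
Moreover, from a point of height $r$, the points at Euclidean distance at least $\varrho$ are seen within an angle $O(r/\varrho)$ of the upward vertical. For doors of the same piece, this gives the following.
\begin{enumerate}[label={(\alph*)}]
\item The distance between a door of level $k$ and a door of level $k+1$ is $t_{k+1}-t_k+O(e^{-k})$, and so is the distance between their marked points. From the marked point of either, the other door is seen within an angle $O(e^{-k})$ of the normal.
\item The distance between doors of level $k$ with indices $l\ne l'$ is at least $k^2-2k-2\log(N_k/|l-l'|)-C$.
\item From the marked point of a door, all the other doors are seen within an angle $1/10$ of the normal.
\end{enumerate}
In particular, distinct doors are at distance at least $1$. We obtain a complete orientable hyperbolic surface $\mathbb{H}^2/\Gamma$. A segment from $x$ to $\gamma x$, with $\gamma\ne1$, meets at least two doors, so $d(x,\gamma x)\ge1$. From now on, pieces and doors are taken in the universal cover.

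A \emph{chain} is a sequence of doors $\Delta_k,\Delta_{k+1},\dots$ of levels $k,k+1,\dots$, in which consecutive doors bound a common piece. It converges to an ideal point $\xi$, and two chains have the same limit exactly when they eventually coincide. Let $z_i$ be the marked point of $\Delta_i$. By (a), a horofunction centered at $\xi$ satisfies $b(z_i)-b(z_{i+1})=t_{i+1}-t_i+O(e^{-i})$. So exactly one of them satisfies $b(z_i)+t_i\to0$, and we attach it to the chain. As $\xi$ is seen from $z_k$ almost along the normal,
\begin{equation}\label{ondoor}
b\ge-t_k-C\quad\text{on }\Delta_k .
\end{equation}

Let $Z(\Delta)$ be the set of horofunctions attached to the chains that start at a door $\Delta$ of level $k$. It is identified with $\prod_{i>k}\{1,\dots,N_i\}$. We give it the uniform product measure, scaled to have mass $1/V_k$. The set $Z(\Delta)$ is the disjoint union of the sets $Z(\Delta')$ over the $N_{k+1}$ possible next doors. So these measures agree on overlaps, and they define a $\Gamma$-invariant measure $\nu$ on $Z=\bigcup Z(\Delta)$. Note that $Z$ contains at most one horofunction with a given center.

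The chains that start from a fixed lift of $P_{k_0}$ form a product space that meets every orbit in $Z$. Two sequences of this space with the same tail lie in the same orbit, because $\Gamma$ permutes the lifts of each $P_k$ transitively. By Kolmogorov's zero-one law, $\nu$ is ergodic.

\begin{lemma}\label{decay}
For suitable $E$ and $k_0$, and for every $R>0$, the function
\[
I(x)=\int_{\{b\,|\,b(x)\le R\}}e^{-ab(x)}\,\dd\nu(b)
\]
is bounded on each piece, and is at most $e^{-2j^2}$ on the lifts of $P_j$ for large $j$. In particular, $\nu$ is Radon.
\end{lemma}

\begin{proof}
Up to a factor $e^R$, we may replace $a$ by any $s\in[\delta,s_0]$. Put $w_k=N_ke^{-sk^2}$. Let $x$ be in a lift of $P_j$ and let $b\in Z$. The ray from $x$ to $\xi(b)$ crosses doors $\Delta^1,\Delta^2,\dots$ of levels $k_1,k_2,\dots$. Let $q$ be the first index from which all crossings are upwards, and put $k=k_q$. Then $b\in Z(\Delta^q)$ and, by \eqref{ondoor},
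\begin{equation}\label{length}
b(x)\ge\sum_{i<q}d(\Delta^i,\Delta^{i+1})-t_k-C .
\end{equation}
If $q>1$, then $\Delta^{q-1}$ is crossed downwards and has level $k$.

Fix $q$ and the directions of the first $q$ crossings. This determines the levels. We sum $\exp(-s\sum_{i<q} d(\Delta^i,\Delta^{i+1}))$ over the choices of doors. There are $N_{k_1}$ choices for $\Delta^1$. If $k_{i+1}\ne k_i$, the choice of $\Delta^{i+1}$ contributes at most $CN_{k_{i+1}}e^{-s(k_i^2+k_{i+1}^2)/2}$, by (a). If $k_{i+1}=k_i$, the same bound holds with an extra factor $e^{k_i}$, by (b) and the inequality $\sum_{l\le N}l^{-2s}\le CN^{1-2s}$. In this second case one of the two crossings is downwards. Since $e^{st_k+sk^2/2}/V_k=\prod_{k_0<i\le k}w_i^{-1}$, the contribution to $\int e^{-sb(x)}\dd\nu$ is at most
\[
C^qe^{sk_1^2/2}\prod_{k_0<i\le k}w_i^{-1}\ \prod_{i=1}^qw_{k_i}\ \prod_{\text{down}}e^{2k_i}
=C^qe^{sk_1^2/2}\prod_{k_0<i\le j}w_i^{-1}\ \prod_{\text{down}}(e^{k_i}w_{k_i})^2 .
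\]
The last product on each side is over the downward crossings. The equality holds because the path goes from a lift of $P_j$ to a lift of $P_k$.

If $q>1$, then $q=2\#\{\text{down}\}+k-j\le2\sum_{\text{down}}k_i$. Let $C_1=1+\log(4C)$, and suppose that $w_{k_i}\le e^{-C_1k_i}$ at all downward crossings. Then $C^q\prod_{\text{down}}(e^{k_i}w_{k_i})^2\le4^{-q}$. There are at most $2^q$ choices of directions. Summing over $q$, we obtain
\begin{equation}\label{total}
I(x)\le Ce^Re^{(j+1)^2}\prod_{k_0<i\le j}w_i^{-1}.
\end{equation}
The inequality $w_i\le e^{-C_1i}$ holds for all $i\ge i_0$ if $s=\delta+(E+C_1+1)/i_0$. We take $k_0$ so large that this value is at most $s_0$ for $i_0\ge k_0$. The choice $i_0=k_0$ shows that $I$ is bounded on each piece.

For large $j$ we can do better. Let $i$ be the lowest level crossed by the ray, and suppose $i<j$. By (a) and \eqref{length},
\[
b(x)\ge(t_j-t_i)+(t_k-t_i)-t_k-C=t_j-2t_i-C .
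\]
Since $t_j\sim j^3/3$ and $(3/4)^3<1/2$, the condition $b(x)\le R$ forces $i\ge3j/4$ for large $j$. So \eqref{total} holds with $i_0=3j/4$. As $-\log w_i\le(s-\delta)i^2-Ei$, it gives
\[
\log I(x)\le\Big(1+\frac49(E+C_1+1)-\frac E2\Big)j^2+o(j^2).
\]
Because $4/9<1/2$, we can choose $E$ so that the coefficient is less than $-2$.
\end{proof}

\subsection{Change of metric and finiteness}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathcal{C}$ be the convex hull of the limit set. By (c), the limit set is seen from a marked point within an angle $1/10$ of the two normals. So $\mathcal{C}$ meets each door within distance $1$ of its marked point. All limit points lie behind the doors of any given piece, so the intersection of $\mathcal{C}$ with the piece is the convex hull of its intersection with these doors. In $P_j$, it is thus contained in the ball of radius $j^2$ about $\sqrt{-1}$. Being convex, it has area and perimeter $O(e^{j^2})$. By Lemma \ref{decay}, the function $I$ is integrable on $\mathcal{C}/\Gamma$ for the area, and on $\partial\mathcal{C}/\Gamma$ for the length.

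Each component of the complement of $\mathcal{C}$ is a half-plane, with metric $\dd r^2+\cosh^2r\,\dd\vartheta^2$ in Fermi coordinates. Take a smooth function $\chi$ with values in $[a^2,1]$, equal to $1$ near $0$ and to $a^2$ for $r\ge1$. We replace $\cosh r$ by the solution of $f''=\chi f$ with $f(0)=1$ and $f'(0)=0$. It satisfies $f(r)=O(e^{ar})$. The new metric is smooth, complete and $\Gamma$-invariant, and its curvature lies in $[-1,-a^2]$. Let $M$ be the quotient.

The set $\mathcal{C}$ is still convex and its metric has not changed. Projection onto $\mathcal{C}$ does not increase displacements, so $M$ has no cusps. The horofunctions centered at limit points are determined by their restrictions to $\mathcal{C}$, which are the same for both metrics. Thus $\nu$ defines an ergodic invariant Radon measure for the new metric.

Let $y$ be at distance $r>0$ from $\mathcal{C}$, with projection $y'$. For $b\in Z$, the angle at $y'$ between $y$ and $\xi(b)$ is at least $\pi/2$. Hence $b(y)\ge b(y')+r-C_2$, where $C_2$ depends only on $a$. With $R=C_2+1$, the condition $|b(y)|\le1$ implies $r\le R-b(y')$. Moreover $\int_0^{R-b(y')}f(r)\,\dd r=O(e^{-ab(y')})$. It follows that
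\[
\int_M\nu\{b\,|\,|b(y)|\le1\}\,\dd y\le C_3\int_{\mathcal{C}/\Gamma}I+C_3\int_{\partial\mathcal{C}/\Gamma}I<\infty .
\]

Let $m_\tau$ be the invariant measure on $T^1M$ associated to the image of $\nu$ under $b\mapsto b-\tau$. By the coarea formula, the left-hand side above equals $\int_{-1}^1m_\tau(T^1M)\,\dd\tau$. So $m_\tau$ is finite for almost every $\tau\in[-1,1]$. These measures are ergodic. They are mutually singular, because $Z$ contains at most one horofunction with a given center. Finally, we multiply the metric by $a^2$ to bring the curvature into $[-\kappa^2,-1]$.
\end{proof}

\subsection{Final remark}

The two theorems leave open the borderline case $\kappa=2$. They also concern the Riemannian volume of horospheres in negative curvature, whereas \cite{BC} allows zero curvature and parametrizes horocycles by the conditionals of the Bowen-Margulis measure. Theorem \ref{thm_returns} does not depend on the parametrization, but we do not know how to extend it to rank $1$ manifolds. Theorem \ref{thmB} shows that, for arc length, a uniqueness theorem on the whole unit tangent bundle of a noncompact rank $1$ surface needs an additional hypothesis.

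\end{document}
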